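\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}{Open Problem}
\newcommand{\E}{\mathbb{E}}
\newcommand{\tc}{\mathcal{TC}^0}
\newcommand{\HH}{\mathsf{H}}
\newcommand{\pmset}{\{-1,1\}}
\newcommand{\bitset}{\{0,1\}}
\newcommand{\polylog}{\mathrm{polylog}}
\newcommand{\norm}[1]{\lVert#1\rVert}

\title{The Wire Complexity of Pseudorandom Functions\\ in Threshold Circuits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
How many wires does a threshold circuit of depth $d$ need in order to compute a pseudorandom function? Fan, Li, and Yang (2022) showed that $n^{1+O(1.61^{-d})}$ wires suffice, provided that $\tc$ contains pseudorandom functions at all, and that $n^{1+\Omega(c^{-d})}$ wires are needed, for some larger constant $c$. We close this gap. Under the same (necessary) assumption, the answer is $n^{1+\Theta((1+\sqrt2)^{-d})}$.

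This follows from an unconditional result. We determine the wire complexity of almost-universal hashing by threshold circuits up to polylogarithmic factors, for every depth $d\ge2$ and every output length above $\polylog(n)$. The upper bound uses only majority gates.

The lower bound holds even for polynomial threshold gates of degree $\Delta$, and loses only a factor of $\mathrm{poly}(\Delta)$. It thus gives super-linear wire lower bounds for gates of degree $n^{\Omega(1)}$, whereas previous bounds required degree $o(\sqrt{\log n})$.
\end{abstract}

\tableofcontents

\section{Introduction}

A pseudorandom function (PRF) is a distribution over Boolean functions that no efficient algorithm with oracle access can tell apart from a uniformly random function. Under standard assumptions, PRFs can be computed in $\tc$, the class of polynomial-size, constant-depth circuits of majority gates~\cite{nr04,bpr12}. The question studied here is how \emph{sparse} these circuits can be.

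The answer also matters for circuit lower bounds. Many lower bound proofs give an efficient test that accepts a random function and rejects every function in the circuit class~\cite{rr97}. When the test makes only polynomially many queries, Fan, Li, and Yang~\cite{fly22} call the proof \emph{black-box natural}. Such proofs cannot reach any size at which the class contains PRFs. For threshold circuits this is a pressing concern, because the known lower bounds are only slightly super-linear, and modest improvements for suitable problems would have major consequences~\cite{tel18,ct19,cjw19}.

Fan, Li, and Yang showed that if $\tc$ contains PRFs, then it contains PRFs of depth $d$ with $n^{1+O(\varphi^{-d})}$ wires, where $\varphi\approx1.618$ is the golden ratio. They also proved a lower bound of $n^{1+\Omega(c^{-d})}$ for some constant $c$, which left the correct base undetermined. The golden ratio comes from the best known circuits for parity~\cite{ps94}, which have not been improved in three decades.

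In this work we show that the correct base is $\theta=1+\sqrt2$. We start from the idea that underlies Tell's quantified derandomization of sparse threshold circuits~\cite{tel18} (following~\cite{css16}): once enough of its inputs are random, a threshold gate is likely to be extremely biased, and can be replaced by a constant. We apply this idea in two directions. Applied to an arbitrary circuit, it gives a distinguisher. Applied to the circuits for parity, it deletes most of their gates and gives a sparser construction. The two calculations lead to the same recurrence.

\subsection{Our results}

Let $P_0=0$, $P_1=1$ and $P_{k+1}=2P_k+P_{k-1}$ be the Pell numbers, and for $k\ge1$ let
\[
Q_k=P_k+P_{k-1}-1=\tfrac12\big(\theta^k+(-\theta)^{-k}\big)-1 .
\]
Thus $Q_1,Q_2,\ldots=0,2,6,16,40,\ldots$, and $Q_{k+1}=Q_k+2P_k$. In all of our results the depth $d$ may grow with $n$, as long as $2\le d\le\log n$. Formal definitions appear in Section~\ref{sec:pre}.

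\subsubsection{Pseudorandom functions}

\begin{theorem}[the wire complexity of PRFs]\label{thm:prf}
\leavevmode
\begin{enumerate}
\item Every PRF that is computed by linear threshold circuits of depth $d$ requires $n^{1+1/Q_d}/\polylog(n)$ wires. Sparser circuits are distinguished from random, with advantage $1/4$, by two queries.
\item Assume that some PRF is computed by $\tc$ circuits of depth $d_0$. Then, for every $d\ge d_0+2$, some PRF is computed by majority circuits of depth $d$ with $n^{1+1/Q_{d-d_0}}\cdot\polylog(n)$ wires.
\end{enumerate}
\end{theorem}

For constant $d$, both bounds are of the form $n^{1+\Theta(\theta^{-d})}$. They differ only by the shift of $d_0$ in the depth, which comes from the assumed PRF. Hence black-box natural proofs reach the base $1+\sqrt2$ of the classical lower bound of Impagliazzo, Paturi, and Saks~\cite{ips97}, and under the assumption they reach no further. For growing depth we obtain the leading constant as well.

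\begin{corollary}[the depth of quasi-linear PRFs]\label{cor:depth}
If $\tc$ contains a PRF, then the least depth at which threshold circuits with $n\cdot\polylog(n)$ wires compute a PRF is $(1+o(1))\cdot\log_\theta\log n$.
\end{corollary}

\subsubsection{Almost-universal hashing}

For hashing there is neither an assumption nor a shift in the depth. For $1\le m\le n$, let
\[
\HH(n,m,d)=n\cdot\max\Big\{(n/m)^{1/(Q_d+P_d)},\ (n/m^2)^{1/Q_d}\Big\}.
\]

\begin{theorem}[the wire complexity of hashing]\label{thm:hash}
Let $\log^5n\le m\le n$.
\begin{enumerate}
\item There is a hash family from $n$ bits to $m$ bits, with collision probability $n^{-\omega(1)}$, that is computed by majority circuits of depth $d$ with $\HH(n,m,d)\cdot\polylog(n)$ wires.
\item Every hash family from $n$ bits to $m$ bits, with collision probability at most $1/2$, requires $\HH(n,m,d)/\polylog(n)$ wires in linear threshold circuits of depth $d$.
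\end{enumerate}
\end{theorem}

For example, hashing to $\polylog(n)$ bits in depths $2$, $3$ and $4$ takes $n^{3/2}$, $n^{7/6}$ and $n^{17/16}$ wires, up to polylogarithmic factors. The best known circuits for even one parity bit use $n^2$, $n^{3/2}$ and $n^{5/4}$ wires in these depths.

\subsubsection{Polynomial threshold gates}

Much stronger gates do not change these answers. For a function $C$ with $n$ input bits and any number of outputs, let $I(C)=\sum_{i\in[n]}\Pr_x[C(x)\ne C(x^{\oplus i})]$, where $x$ is uniform and $x^{\oplus i}$ is $x$ with its $i^{th}$ bit flipped.

\begin{theorem}[a lower bound for polynomial threshold circuits]\label{thm:lower}
Let $C$ be a circuit of depth $d$, with $n$ inputs and $m\le n$ outputs, whose gates are polynomial threshold functions of degree at most $\Delta$. If $I(C)\ge n/4$, then the number of wires in $C$ is
\[
\Omega\!\left(\frac{\HH(n,m,d)}{d\cdot\Delta^{8}\cdot\log^6n}\right).
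\]
\end{theorem}

A circuit that agrees with parity on $5/8$ of the inputs has $I(C)\ge n/4$. So for constant $d$, such a circuit needs $n^{1+\Omega(1)}$ wires even when its gates have degree $n^{1/(9Q_d)}$. The previous lower bounds for such circuits, by Kabanets, Kane, and Lu~\cite{kkl17}, apply to degree $\Delta\ll\sqrt{\log n/\log\log n}$. The improvement comes from a restriction lemma whose loss is polynomial in the degree (Proposition~\ref{prop:rest}).

\subsection{Organization}

Section~\ref{sec:bg} discusses earlier work, Section~\ref{sec:overview} outlines the proofs, and Section~\ref{sec:pre} contains definitions and the two external results that we use. We construct the hash family in Section~\ref{sec:hash} and prove Theorem~\ref{thm:lower} in Section~\ref{sec:lower}. Section~\ref{sec:prf} derives the remaining statements, and Section~\ref{sec:open} poses an open problem.

\section{Background and previous work}\label{sec:bg}

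\subsection{Parity in sparse threshold circuits}

Parity has majority circuits of depth $d$ with $n^{1+O(\varphi^{-d})}$ wires~\cite{bbl92,ps94}. These circuits write the parity of a block as a linear combination of threshold gates, and feed that combination directly to the next layer. We use the same device. We also use the observation that $O(\sqrt n)$ gates in depth two suffice to compute parity on most inputs (\cite{srk94}; see also~\cite{css16}).

Impagliazzo, Paturi, and Saks~\cite{ips97} proved a worst-case lower bound of $n^{1+\Omega(\theta^{-d})}$ wires for parity, and the recurrence in our lower bound is theirs. Chen, Santhanam, and Srinivasan~\cite{css16} proved average-case bounds, with a larger base. Very recently, Zhou and Li~\cite{zl26} improved the base in the worst-case bound to $2$. Together with Theorem~\ref{thm:prf}, their result shows that at large constant depths PRFs are cheaper than parity (if $\tc$ contains PRFs).

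\subsection{Sparse encodings and pseudorandom functions}

Tell~\cite{tel18} computed codes and extractors with $n^{1+O(1/d)}$ wires, by encoding short blocks in each of several rounds. Chen and Tell~\cite{ct19} reduced the exponent to $1+O(\varphi^{-d})$, and Fan, Li, and Yang~\cite{fly22} obtained the same exponent for hashing and for PRFs (see also~\cite{cly22}). As in~\cite{fly22}, we get a PRF by hashing the input and applying a PRF to the short result, which is an idea of Levin~\cite{lev87}. The linear map behind our hash family is a form of tree hashing~\cite{wc81}. What is new is the circuit that evaluates it.

\subsection{Restrictions of threshold gates}

A random restriction leaves a linear threshold function extremely biased, with high probability. This was proved in~\cite{css16}, and was sharpened and derandomized in~\cite{tel18}. For degree $\Delta$, Kabanets, Kane, and Lu~\cite{kkl17} showed that if each variable stays alive with probability $\eta$, then the gate fails to be $2^{-t}$-close to a constant with probability at most $\sqrt\eta\cdot(t\log(1/\eta))^{O(\Delta^2)}$.

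In Gaussian space, restriction lemmas with milder dependence on $\Delta$ were proved in~\cite{ost20,km22}. From these works we borrow the idea of tracking a weighted norm of all the derivatives of a polynomial. We also rely on the recent proof of the asymptotic Gotsman--Linial conjecture~\cite{ope26}. That result is needed only for large $\Delta$: for constant $\Delta$, the bounds in~\cite{kkl17} can take its place, with a larger polylogarithmic loss.

\section{Overviews of the proofs}\label{sec:overview}

We ignore polylogarithmic factors in this section.

\subsection{The construction}

The parity of $b$ bits with sum $S$ is an alternating sum of the $b$ gates $[S\ge j]$. Now XOR the bits with a secret random mask. For every fixed input, $S$ becomes a binomial random variable, so all but about $\sqrt b$ of the gates are extremely biased. We replace those gates by constants. The circuit now errs on some inputs, but an algorithm that does not know the mask is unlikely to find them.

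Let level $k$ hash blocks of $w_k^2$ bits to a few bits each. Each resulting bit is represented by $w_k$ gates. Level $k$ receives $n/(w_1\cdots w_{k-1})^2$ bits, and each of them is represented by $w_{k-1}$ gates and is read by $w_k$ gates. So this level has
\begin{equation}\label{eq:balance}
n\cdot\frac{w_kw_{k-1}}{(w_1\cdots w_{k-1})^2}
\end{equation}
wires. This equals $nw$ at every level exactly when $w_k=w^{P_k}$.

\subsection{The lower bound}

We remove the levels one at a time, as in~\cite{css16,tel18}. To remove level $k$, we keep each variable alive with probability $1/w_k^2$. Each bottom gate becomes extremely biased except with probability $1/w_k$. We replace the biased gates by constants, and fix the variables that feed the other gates, unless the gate has only one live input. Since only a $1/w_k$ fraction of the bottom gates survive, the next level has proportionally fewer wires coming from variables. The fraction of live variables that we have to fix at level $k$ turns out to be the number of wires divided by the quantity in Eq.~\eqref{eq:balance}. This is why the bounds match.

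The main step is to show that a gate of degree $\Delta$ becomes extremely biased, with a loss of only $\mathrm{poly}(\Delta)$. A bound on average sensitivity says that the \emph{sign} of a polynomial is stable under noise. We need its \emph{magnitude} to be stable too. To show this, we enlarge a subcube one direction at a time, and follow the average degree of the polynomial on that subcube. This average is a ratio of two low-degree polynomials in the outside variables, so the sensitivity bound shows that it changes slowly. It also never exceeds $\Delta$, and therefore the contribution of a single direction must be small.

\section{Preliminaries}\label{sec:pre}

Logarithms are to base $2$ unless indicated, and $n$ is sufficiently large.

\subsection{Circuits}

A polynomial threshold function (PTF) of degree $\Delta$ is the sign of a real polynomial of degree at most $\Delta$. By shifting the constant term, we may assume that the polynomial is nonzero on the whole cube. A linear threshold gate is a PTF of degree one. A majority gate is a linear threshold gate whose weights are $\pm1$ (on inputs in $\bitset$). Such a gate is the usual majority of literals after padding with constants, which at most doubles its fan-in.

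In a circuit of depth $d$, the variables are at level $0$ and the gates are at levels $1,\ldots,d$. Every wire goes from a lower level to a higher one, and may skip levels. The outputs are gates.

\subsection{Hash families and pseudorandom functions}

A \emph{hash family} is a distribution over circuits $h:\bitset^n\to\bitset^m$. Its \emph{collision probability} is $\max_{x\ne y}\Pr_h[h(x)=h(y)]$. A \emph{PRF} is a polynomial-time samplable distribution over circuits $\bitset^n\to\bitset$, for each $n$, that every polynomial-size oracle circuit distinguishes from a random function with advantage $n^{-\omega(1)}$. The key is hard-wired, as in~\cite{fly22}. The depth and the number of wires of a distribution are the maxima over its support.

\subsection{Polynomials}

A \emph{vector polynomial} of degree $\Delta$ is a map $V(x)=\sum_{|U|\le\Delta}\widehat V(U)\prod_{i\in U}x_i$ from $\pmset^K$ to a Euclidean space. We write $\partial_A$ for the partial derivative with respect to all variables in $A$, and $x^{\oplus T}$ for $x$ with the coordinates in $T$ flipped. A set is \emph{$\eta$-random} if it contains each element independently with probability $\eta$. An \emph{$\eta$-restriction} keeps an $\eta$-random set of variables alive and fixes the rest uniformly.

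\begin{theorem}[hypercontractivity; see {\cite[Chp.~9]{odo14}}]\label{thm:hyper}
For every vector polynomial $V$ and every $q\ge2$, it holds that $\big(\E_x\norm{V(x)}^q\big)^{2/q}\le\sum_U(q-1)^{|U|}\norm{\widehat V(U)}^2$.
\end{theorem}

The vector form follows from the scalar one by the triangle inequality in $L^{q/2}$.

\begin{theorem}[average sensitivity of PTFs; \cite{ope26}]\label{thm:gl}
Every PTF $f$ of degree $\Delta\ge1$ on $K$ variables satisfies $I(f)\le8\Delta\sqrt K$.
\end{theorem}

\section{A hash family in sparse $\tc$}\label{sec:hash}

We prove a more general form of the first item of Theorem~\ref{thm:hash}. That item is the case $t=\lceil\log^2n\rceil$.

\begin{theorem}[Theorem~\ref{thm:hash}(1), restated]\label{thm:hash:full}
Let $t\ge\log n+3$ be an integer, and let $8t^2\le m\le n$. There is a polynomial-time samplable hash family from $n$ bits to $m$ bits, with collision probability at most $2d\cdot2^{-t}$, that consists of majority circuits of depth $d$ with $O(d\cdot t^5\cdot\HH(n,m,d))$ wires.
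\end{theorem}

\begin{proof}
Let $w=\lceil8t^2\cdot\HH(n,m,d)/n\rceil$. Let $N_1=\lceil n/t\rceil$, and for $k\in[d]$ let
\[
\beta_k=\min\{N_k,\,w^{2P_k}\},\qquad N_{k+1}=\lceil N_k/\beta_k\rceil .
\]
Then $N_{k+1}\beta_k\le2N_k$, and by induction $N_k=\lceil N_1/w^{Q_k}\rceil$. We also set $\beta_0=1$.

\paragraph{An affine map.}
For an input $x$ we define strings $z^{(k)}\in\bitset^{tN_k}$. The string $z^{(1)}$ is $x$ padded with zeroes. To obtain $z^{(k+1)}$, split the positions of $z^{(k)}$ into $N_{k+1}$ blocks of size at most $t\beta_k$. For each block choose $t$ \emph{gadgets}, all independently. A gadget is a uniformly random subset $A$ of the block, together with a uniformly random mask $r\in\bitset^A$. Its \emph{sum} is the integer
\[
S=\sum_{i\in A}\big(z^{(k)}_i\oplus r_i\big),
\]
and it contributes the bit $S\bmod2$ to $z^{(k+1)}$. Its \emph{window} $\{a,\ldots,b\}$ is the set of integers within distance $t\sqrt{\beta_k}$ of $|A|/2$. Whenever $S$ is in the window,
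\begin{equation}\label{eq:window}
S\bmod2=(a\bmod2)+\sum_{j=a+1}^{b}(-1)^{j+1}\cdot[S\ge j].
\end{equation}

\paragraph{The circuit.}
To each bit $z^{(k)}_i$ we associate an expression $Z^{(k)}_i$. For $k=1$ this is a variable or the constant $0$. For $k>1$ it is an integer plus a $\pm1$-combination of at most $2t\sqrt{\beta_{k-1}}$ gates at level $k-1$, and different bits use disjoint sets of gates.

Consider a gadget $(A,r)$ that is applied to $z^{(k)}$. Let $\widetilde S$ be the sum over $i\in A$ of $Z^{(k)}_i$ (when $r_i=0$) or of $1-Z^{(k)}_i$ (when $r_i=1$). Place the gates $[\widetilde S\ge j]$, for $a<j\le b$, at level $k$. There are at most $2t\sqrt{\beta_k}$ of them, and their weights are $\pm1$. The expression for the new bit is the right-hand side of Eq.~\eqref{eq:window}, with $\widetilde S$ in place of $S$. The outputs of the circuit are all the gates at level $d$.

\paragraph{The collision probability.}
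Fix $x\ne y$. If $z^{(k)}(x)\ne z^{(k)}(y)$, then the two strings differ in some block. Each of the $t$ gadgets of that block gives them different bits with probability $1/2$, independently. Hence $z^{(d+1)}(x)=z^{(d+1)}(y)$ with probability at most $d\cdot2^{-t}$.

The mask of a gadget is independent of the string to which the gadget is applied. So on a fixed input, and given $A$, the sum $S$ is distributed as $\mathrm{Bin}(|A|,1/2)$, where $|A|\le t\beta_k$. By Hoeffding's inequality, $S$ is outside the window with probability at most $2e^{-2t}$. There are at most $dtN_1\le2dn$ gadgets. Thus, except with probability $8dn\cdot e^{-2t}\le d\cdot2^{-t}$, all sums are inside their windows on both $x$ and $y$.

In that case, induction on $k$ shows that $Z^{(k)}=z^{(k)}$ on both inputs. Since $Z^{(d+1)}$ is a function of the outputs of the circuit, a collision then implies that $z^{(d+1)}(x)=z^{(d+1)}(y)$.

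\paragraph{Counting the wires.}
Level $k$ has $tN_{k+1}$ gadgets, so the number of wires entering it is at most
\[
tN_{k+1}\cdot2t\sqrt{\beta_k}\cdot t\beta_k\cdot2t\sqrt{\beta_{k-1}}\le8t^4\cdot N_k\sqrt{\beta_k\beta_{k-1}} .
\]
We claim that $N_k\sqrt{\beta_k\beta_{k-1}}\le2N_1w$. If $N_k\ge2$, then $N_k\le2N_1/w^{Q_k}$, whereas $\sqrt{\beta_k\beta_{k-1}}\le w^{P_k+P_{k-1}}=w^{Q_k+1}$. If $N_k=1$, then $\beta_k=1$ and $\beta_{k-1}\le N_1$. This proves the claim, so the circuit has $O(dt^3nw)=O(dt^5\cdot\HH(n,m,d))$ wires.

\paragraph{Counting the outputs.}
Let $\xi=n/w^{Q_d}$, so that $N_d\le2\max\{1,\xi\}$. The number of outputs is at most
\[
2t^2N_{d+1}\sqrt{\beta_d}\le\frac{4t^2N_d}{\sqrt{\beta_d}}
=4t^2\max\Big\{\sqrt{N_d},\frac{N_d}{w^{P_d}}\Big\}
\le8t^2\max\Big\{1,\sqrt\xi,\frac{\xi}{w^{P_d}}\Big\}.
\]
Since $Q_d\ge2$, the choice of $w$ gives $w^{Q_d}\ge(8t^2)^2\cdot n/m^2$ and $w^{Q_d+P_d}\ge8t^2\cdot n/m$. So each term in the last maximum is at most $m/8t^2$. We pad the output with constants to length $m$.
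\end{proof}

\section{A lower bound for polynomial threshold circuits}\label{sec:lower}

The proof of Theorem~\ref{thm:lower} has four steps. We show that vector polynomials are stable under noise, then analyze a single gate, then a single level, and finally the entire circuit.

\subsection{Noise stability of vector polynomials}

For nonzero vectors $v$ and $v'$, let $\psi(v,v')=\norm{v-v'}^2/(\norm v^2+\norm{v'}^2)$.

\begin{lemma}[relative noise stability]\label{lem:stable}
Let $V$ be a vector polynomial of degree $\Delta\ge1$ that is nonzero on the whole cube, and let $0<\nu\le1/4$. For a uniform $x$ and an independent $\nu$-random set $T$,
\[
\E\big[\psi\big(V(x),V(x^{\oplus T})\big)\big]=O\big(\Delta^2\sqrt\nu\cdot\log(1/\nu)\big).
\]
\end{lemma}

\begin{proof}
Let $M=\lfloor1/\nu\rfloor\ge4$. We first reduce to flipping a single coordinate, as in the proof of Peres' theorem (see~\cite[Sec.~5.5]{odo14}). Choose disjoint sets $T_1,\ldots,T_M$ by placing each coordinate, independently, in each $T_j$ with probability $\nu$. For $y\in\pmset^M$, let $F(y)$ be the value of $V$ at the point obtained from $x$ by flipping every $T_j$ for which $y_j=-1$. Then $F$ has degree $\Delta$. For uniform $y$ and $j\in[M]$, the pair $(F(y),F(y^{\oplus j}))$ is distributed as $(V(x),V(x^{\oplus T}))$. So it suffices to prove, for every fixed $F$, that
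\begin{equation}\label{eq:edge}
\E_{y,j}\big[\psi(F(y),F(y^{\oplus j}))\big]=O\big(\Delta^2\log M/\sqrt M\big).
\end{equation}

For $J\subseteq[M]$, consider the subcube through $y$ in which the variables of $J$ are alive. Let $Z_J(y)>0$ be the average of $\norm F^2$ on this subcube, and for $j\in J$ let $D_{j,J}(y)$ be the average of $\norm{\partial_jF}^2$ on it. Both are polynomials of degree at most $2\Delta$ in the variables outside $J$. Let
\[
\mu_J(y)=\sum_{j\in J}\frac{D_{j,J}(y)}{Z_J(y)} .
\]
By Parseval's identity, $0\le\mu_J(y)\le\Delta$. Let $e_k=\E[\mu_J(y)]/k$, for uniform $y$ and a uniform set $J$ of size $k$. Note that the left-hand side of Eq.~\eqref{eq:edge} equals $2e_1$, and that $e_k\le\Delta/k$.

Now let $i$ be uniform outside $J$, and let $J'=J\cup\{i\}$. Then $Z_{J'}(y)$ is the average of $Z_J(y)$ and $Z_J(y^{\oplus i})$. Likewise, for $j\in J$, the value $D_{j,J'}(y)$ is the average of $D_{j,J}(y)$ and $D_{j,J}(y^{\oplus i})$. A ratio of sums is at least the smaller of the two ratios, so
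\[
\sum_{j\in J}\frac{D_{j,J'}(y)}{Z_{J'}(y)}\ \ge\ \mu_J(y)-\big|\mu_J(y)-\mu_J(y^{\oplus i})\big| .
\]
By symmetry, the expectation of the left-hand side is $k\cdot e_{k+1}$. For every real $\tau$, the indicator of $\mu_J>\tau$ is a PTF of degree $2\Delta$ in the $M-k$ variables outside $J$. By Theorem~\ref{thm:gl}, flipping $i$ changes this indicator with probability at most $16\Delta/\sqrt{M-k}$. Integrating over $\tau\in[0,\Delta]$ gives
\[
k\cdot(e_k-e_{k+1})\le\E\big|\mu_J(y)-\mu_J(y^{\oplus i})\big|\le\frac{16\Delta^2}{\sqrt{M-k}} .
\]
Divide by $k$ and sum over $1\le k<k^*=\lceil\sqrt M\rceil$, noting that $M-k\ge M/2$ in this range. We get $e_1\le\Delta/k^*+O(\Delta^2\log M/\sqrt M)$, which proves Eq.~\eqref{eq:edge}.
\end{proof}

\subsection{Restrictions and a single gate}

\begin{proposition}[restriction lemma for a PTF]\label{prop:rest}
Let $f$ be a PTF of degree $\Delta\ge1$, let $t\ge2$, and let $0<\eta\le1$. The probability that an $\eta$-restriction of $f$ is not $2^{-t}$-close to a constant is
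\[
O\big(\Delta^{5/2}\cdot(\Delta+t)\cdot\sqrt\eta\cdot\log(2\Delta/\eta)\big).
\]
\end{proposition}

\paragraph{A high-level description of the proof.}
We want the constant term of the restricted polynomial to dominate its other coefficients, even when these are amplified. We split the live variables into two sets $B$ and $T$, and form the vector of all amplified derivatives in $B$. If the constant term does not dominate, then flipping $T$ changes this vector noticeably. By Lemma~\ref{lem:stable}, that is unlikely.

\begin{proof}
We may assume that $\eta\le1/4$. Let $f=\mathrm{sgn}(p)$, and let $R=5\Delta+t$, so that $(1+3/R)^\Delta\le2$. For a restriction $\rho$, denote by $c_C$ the Fourier coefficients of the restricted polynomial, and let
\[
Z=\sum_CR^{|C|}c_C^2>0,\qquad s(\rho)=1-c_\emptyset^2/Z .
\]
If $s(\rho)\le1/5$, then $\sum_{C\ne\emptyset}R^{|C|}c_C^2\le c_\emptyset^2/4$. In this case Theorem~\ref{thm:hyper} shows that the $L^t$-norm of $p-c_\emptyset$ on the subcube is at most $|c_\emptyset|/2$. So $p$ has the sign of $c_\emptyset$ on all but a $2^{-t}$ fraction of the subcube. By Markov's inequality, it remains to prove that
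\begin{equation}\label{eq:goal}
\E[s(\rho)]=O\big(\Delta^{5/2}R\sqrt\eta\cdot\log(2\Delta/\eta)\big).
\end{equation}

Place each live variable in $T$ with probability $\kappa=1/(2\Delta)$, and otherwise in $B$. Let $x$ be uniform in the subcube of $\rho$, and let
\[
V_B(x)=\big(R^{|A|/2}\cdot\partial_Ap(x)\big)_{A\subseteq B}.
\]
This is a vector polynomial of degree $\Delta$. It never vanishes, because $p$ is one of its coordinates. Define
\[
X=\norm{V_B(x)-V_B(x^{\oplus T})}^2,\qquad Y=\norm{V_B(x)}^2+\norm{V_B(x^{\oplus T})}^2 .
\]

\paragraph{An upper bound on $\E[X/Y]$.}
Over the entire experiment, $x$ is uniform and independent of $(B,T)$. Given $B$, the set $T$ is a $\nu$-random subset of the complement of $B$, where $\nu=\kappa\eta/(1-(1-\kappa)\eta)$ lies between $\eta/(2\Delta)$ and $\eta/\Delta$. We fix $B$ and the values of $x$ on $B$, and apply Lemma~\ref{lem:stable} in the other variables. This gives
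\begin{equation}\label{eq:upper}
\E[X/Y]=O\big(\Delta^{3/2}\sqrt\eta\cdot\log(2\Delta/\eta)\big).
\end{equation}

\paragraph{A lower bound on $\E[X/Y]$.}
Fix $\rho$ with $s(\rho)>0$, and work on its subcube. The Fourier coefficient of $V_B$ at $U$ has the coordinates $R^{|A|/2}c_{A\cup U}$ for $A\subseteq B\setminus U$, and its other coordinates are zero. So for every $\lambda>0$ and $T'\subseteq T$, the binomial theorem gives
\begin{equation}\label{eq:lift}
\sum_{U:\,U\cap T=T'}\lambda^{|U|}\norm{\widehat{V_B}(U)}^2=\sum_{C:\,C\cap T=T'}c_C^2\cdot(R+\lambda)^{|C\cap B|}\lambda^{|T'|}.
\end{equation}
The difference $V_B(x)-V_B(x^{\oplus T})$ is twice the part of $V_B$ with $|U\cap T|$ odd. We use Eq.~\eqref{eq:lift} with $\lambda=1$ (and Parseval's identity) and with $\lambda=3$ (and Theorem~\ref{thm:hyper} for $q=4$). For every fixed $T$ we obtain
\begin{align*}
\E_x[X]&\ge4\sum_{C:\,|C\cap T|=1}c_C^2R^{|C|-1},\\
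\big(\E_x[X^2]\big)^{1/2}&\le4\sum_{C:\,C\cap T\ne\emptyset}c_C^2\cdot3(R+3)^{|C|-1},\\
\big(\E_x[Y^2]\big)^{1/2}&\le2\sum_Cc_C^2(R+3)^{|C|}\le4Z .
\end{align*}
Let $\Lambda=\kappa\sum_C|C|R^{|C|-1}c_C^2$, and note that $\Lambda\ge s(\rho)Z/(2\Delta R)$. For $|C|\le\Delta$ we have $\Pr[|C\cap T|=1]\ge\kappa|C|/2$ and $\Pr[C\cap T\ne\emptyset]\le\kappa|C|$. Averaging over $T$, the first inequality gives $\E[X]\ge2\Lambda$. The other two, with Cauchy--Schwarz over $x$, give $\E[XY]\le24\Lambda\cdot4Z$. By Cauchy--Schwarz again,
\[
\E[X/Y\mid\rho]\ge\frac{\E[X\mid\rho]^2}{\E[XY\mid\rho]}\ge\frac{\Lambda}{24Z}\ge\frac{s(\rho)}{48\Delta R}.
\]
This bound is trivial when $s(\rho)=0$. Combining it with Eq.~\eqref{eq:upper} proves Eq.~\eqref{eq:goal}.
\end{proof}

We also need to count the live wires of the gates that remain unbiased. From now on assume that $\Delta\le n$. Call a gate \emph{bad} for a restriction if the restricted gate is not $n^{-6}$-close to a constant.

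\begin{lemma}[live wires of a bad gate]\label{lem:wires}
There is $L=O(\Delta^{7/2}\log^3n)$, with $L\ge2$, for which the following holds. Let $f$ be a PTF of degree $\Delta$ on $K\le n$ variables, let $1/n\le\eta\le1$, and let $k$ be the number of variables that an $\eta$-restriction keeps alive. Then
\[
\Pr[f\text{ is bad}]\le L\sqrt\eta/2
\qquad\text{and}\qquad
\E\big[k\cdot\mathbf 1_{k\ge2}\cdot\mathbf 1_{f\text{ is bad}}\big]\le LK\eta^{3/2}.
\]
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:rest} with $t=6\log n$, for all $\eta\ge1/n$ we have $\Pr[f\text{ is bad}]\le L_0\sqrt\eta$, where $1\le L_0=O(\Delta^{7/2}\log^2n)$. Let $L=28L_0\log n$. The first bound follows, and for the second we may assume that $K\ge2$.

Suppose that $\eta\ge1/K$. By the Chernoff bound, $\Pr[k>6\eta K\log n]\le n^{-6}$. So the expectation is at most
\[
6\eta K\log n\cdot L_0\sqrt\eta+n^{-5}\le LK\eta^{3/2}/4 .
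\]

Suppose now that $\eta<1/K$. Consider a fixed restriction with $k\ge2$ live variables. Its probability at rate $\eta$, divided by its probability at rate $1/K$, is at most $(\eta K)^k(1-1/K)^{-K}\le4(\eta K)^2$. By the previous case at rate $1/K$, the expectation is at most $(\eta K)^2\cdot L/\sqrt K\le LK\eta^{3/2}$.
\end{proof}

\subsection{Removing one level}

An \emph{input wire} is a wire that leaves a variable. Throughout, all gates have degree at most $\Delta$.

\begin{proposition}[removing the bottom level]\label{prop:level}
Let $C$ be a circuit of depth $\ell\ge2$ whose outputs are at level $\ell$. Suppose that $C$ has $N\le n$ variables, at most $W\le n^2$ wires, and $W_0$ input wires. For every $1/n\le\eta\le1$ there is a random circuit $C'$ of depth $\ell-1$, with at most $W$ wires and with the same number of outputs, all at its top level, such that the following holds. If $C'$ has $N'$ variables and $W_0'$ input wires, then
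\[
\E[N']\le\eta N,\qquad\E[W_0']\le L\sqrt\eta\cdot W,\qquad
I(C)\le L\sqrt\eta\cdot W_0+\frac{\E[I(C')]+2n^{-3}}{\eta}.
\]
\end{proposition}

\begin{proof}
Apply an $\eta$-restriction $\rho$. Let $D$ be the set of live variables that feed a bad level-$1$ gate with at least two live inputs. By Lemma~\ref{lem:wires}, $\E|D|\le LW_0\eta^{3/2}$.

Fix the variables in $D$ uniformly at random. Every bad level-$1$ gate is now a constant or a literal, and we substitute it into the gates that it feeds. We replace every other level-$1$ gate by the constant to which it is $n^{-6}$-close under $\rho$. The result is $C'$. These substitutions do not increase the degree of any gate or the number of wires.

The bound on $\E[N']$ is immediate. Each input wire of $C'$ comes from a wire of $C$ that leaves either a live variable or a bad gate. Hence $\E[W'_0]\le\eta W+L\sqrt\eta\,W/2\le L\sqrt\eta\,W$.

Finally, fix $\rho$, which determines $D$. Let $x$ be uniform in the subcube of $\rho$, and let its coordinates in $D$ supply the values that define $C'$. By a union bound, $C$ and $C'$ disagree on $x$ with probability at most $Wn^{-6}$. The same holds for $x^{\oplus i}$, for every live $i\notin D$. Counting each $i\in D$ as fully sensitive, we get
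\[
I(C|_\rho)\le|D|+\E[I(C')\mid\rho]+2NWn^{-6}.
\]
The last claim follows, since $\E[I(C|_\rho)]=\eta\cdot I(C)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lower}}

Write $\HH=\HH(n,m,d)$, and note that $\HH\le n^{1+1/Q_d}\le n^{3/2}$. Since $I(C)\ge n/4$, the circuit has at least $n/4$ wires. In particular, the theorem is trivial for $\Delta>n$. We copy each output to level $d$ if it is not there already, which adds at most $n$ wires. Let $W$ be the maximum of $n$ and the resulting number of wires. Then $W$ is at most five times the original number of wires, and we may assume that $W\le n^2$. Let
\[
u=10dL^2\cdot W/n\ \ge1 .
\]
We will show that $u\ge\HH/(80\Delta n)$. This implies that $W\ge\HH/(800d\Delta L^2)$, as required.

If $u^{Q_d}>n$, then $u>\HH/n$ and we are done. Otherwise, let $C_1=C$. For $k=1,\ldots,d-1$, obtain $C_{k+1}$ from $C_k$ by Proposition~\ref{prop:level} with $\eta_k=u^{-2P_k}$. Then $\eta_1\cdots\eta_{k-1}=u^{-Q_k}\ge1/n$ for all $k\le d$. In expectation, $C_k$ has at most $n\cdot u^{-Q_k}$ variables and at most $LW\cdot u^{-P_{k-1}}$ input wires. Unfolding the recursion gives
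\begin{align*}
I(C)&\le\sum_{k=1}^{d-1}u^{Q_k}\cdot Lu^{-P_k}\cdot LWu^{-P_{k-1}}+2dn^{-2}+u^{Q_d}\cdot\E[I(C_d)]\\
&\le n/10+1+u^{Q_d}\cdot\E[I(C_d)],
\end{align*}
because $Q_k-P_k-P_{k-1}=-1$.

The circuit $C_d$ has depth one. If its outputs have fan-ins $K_1,\ldots,K_m$, then Theorem~\ref{thm:gl} gives $I(C_d)\le8\Delta\sum_j\sqrt{K_j}$. The sum of the $K_j$'s is at most the number of input wires, and each $K_j$ is at most the number of variables. By concavity, and since $LW\le nu$,
\begin{align*}
u^{Q_d}\cdot\E[I(C_d)]&\le8\Delta\cdot u^{Q_d}\cdot\min\Big\{\sqrt{mn\cdot u^{1-P_{d-1}}},\ m\sqrt{n\cdot u^{-Q_d}}\Big\}\\
&=8\Delta\cdot\min\Big\{\sqrt{mn\cdot u^{Q_d+P_d}},\ m\sqrt{n\cdot u^{Q_d}}\Big\}.
\end{align*}
Since $I(C)\ge n/4$, the last minimum is at least $n/(80\Delta)$. That is,
\[
u^{Q_d+P_d}\ge\frac{n/m}{(80\Delta)^2}\qquad\text{and}\qquad u^{Q_d}\ge\frac{n/m^2}{(80\Delta)^2}.
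\]
Both exponents are at least $2$, and hence $u\ge\HH/(80\Delta n)$. \qed

\section{Hashing and pseudorandom functions}\label{sec:prf}

\begin{proof}[Proof of Theorem~\ref{thm:hash}(2)]
A family with collision probability at most $1/2$ separates the endpoints of each edge of the cube with probability at least $1/2$. So it contains a circuit $h$ with $I(h)\ge n/2$, to which Theorem~\ref{thm:lower} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:prf}]
For the first item we use the sensitivity test of~\cite{lmn93}. Choose $x$ and $i$ uniformly, query the function at $x$ and at $x^{\oplus i}$, and accept if the answers differ. A random function is accepted with probability $1/2$. By Theorem~\ref{thm:lower} with $m=1$, every circuit with $o(n^{1+1/Q_d}/(d\log^6n))$ wires is accepted with probability less than $1/4$.

For the second item, suppose that the assumed PRF has at most $m^c$ wires on $m$ input bits, where $c\ge1$. Let $m=\lfloor n^{1/c}\rfloor$. Sample $F:\bitset^m\to\bitset$ from this PRF. Independently, sample $h:\bitset^n\to\bitset^m$ from Theorem~\ref{thm:hash:full}, with depth $d-d_0$ and $t=\lceil\log^2n\rceil$. The circuit $F\circ h$ has depth $d$ and at most $n^{1+1/Q_{d-d_0}}\cdot\polylog(n)$ wires.

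Consider a distinguisher of size $q=\mathrm{poly}(n)$, and assume without loss of generality that its queries are distinct. Since $n=\mathrm{poly}(m)$, replacing $F$ by a random function changes the acceptance probability by $n^{-\omega(1)}$. After this replacement, the answers are independent uniform bits until two queries collide under $h$. So we can couple this experiment with the one in which the oracle is a random function on $n$ bits, such that the two agree unless a collision occurs in the latter. In the latter experiment the queries are independent of $h$. Thus a collision occurs with probability at most $q^2\cdot2d\cdot2^{-t}=n^{-\omega(1)}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:depth}]
By Theorem~\ref{thm:prf}(1), a PRF with $n\cdot\polylog(n)$ wires and depth $d\le\log n$ satisfies $n^{1/Q_d}\le\polylog(n)$. Hence $Q_d=\Omega(\log n/\log\log n)$, and so $d\ge(1-o(1))\log_\theta\log n$. Conversely, for a suitable $d=\log_\theta\log n+O(1)$ we have $Q_{d-d_0}\ge\log n$, and Theorem~\ref{thm:prf}(2) applies.
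\end{proof}

\section{Higher security: An open problem}\label{sec:open}

Our results concern the standard notion of security, against polynomial-size distinguishers. In Theorem~\ref{thm:hash:full}, a collision probability of about $2^{-t}$ costs a factor of $t^5$ in the number of wires. The base $1+\sqrt2$ therefore persists for $t=n^{O(\theta^{-d})}$. The construction does not achieve this base for $t=n^\delta$ when $\delta>0$ is independent of $d$. In that regime the blocks in the first levels are shorter than $t$, and none of their gates is biased enough to be deleted.

\begin{problem}[sub-exponential security]
Fix a small $\delta>0$. Determine the number of wires that threshold circuits of depth $d$ need in order to hash $n$ bits to $\sqrt n$ bits with collision probability $2^{-n^\delta}$.
\end{problem}

This question seems closer to the worst-case complexity of parity, for which the correct base is also unknown.

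\begin{thebibliography}{LMN93}
\bibitem[BBL92]{bbl92} P.~Beame, E.~Brisson, and R.~Ladner. The complexity of computing symmetric functions using threshold circuits. \emph{Theoretical Computer Science}, 100(1), 1992.
\bibitem[BPR12]{bpr12} A.~Banerjee, C.~Peikert, and A.~Rosen. Pseudorandom functions and lattices. In \emph{EUROCRYPT}, 2012.
\bibitem[CJW19]{cjw19} L.~Chen, C.~Jin, and R.~Williams. Hardness magnification for all sparse NP languages. In \emph{FOCS}, 2019.
\bibitem[CLY22]{cly22} L.~Chen, J.~Li, and T.~Yang. Extremely efficient constructions of hash functions, with applications to hardness magnification and PRFs. In \emph{CCC}, 2022.
\bibitem[CSS16]{css16} R.~Chen, R.~Santhanam, and S.~Srinivasan. Average-case lower bounds and satisfiability algorithms for small threshold circuits. In \emph{CCC}, 2016.
\bibitem[CT19]{ct19} L.~Chen and R.~Tell. Bootstrapping results for threshold circuits ``just beyond'' known lower bounds. In \emph{STOC}, 2019.
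\bibitem[FLY22]{fly22} Z.~Fan, J.~Li, and T.~Yang. The exact complexity of pseudorandom functions and the black-box natural proof barrier for bootstrapping results in computational complexity. In \emph{STOC}, 2022. Also ECCC TR21-125.
\bibitem[IPS97]{ips97} R.~Impagliazzo, R.~Paturi, and M.~Saks. Size-depth tradeoffs for threshold circuits. \emph{SIAM Journal on Computing}, 26(3), 1997.
\bibitem[KKL17]{kkl17} V.~Kabanets, D.~Kane, and Z.~Lu. A polynomial restriction lemma with applications. In \emph{STOC}, 2017.
\bibitem[KM22]{km22} Z.~Kelley and R.~Meka. Random restrictions and PRGs for PTFs in Gaussian space. In \emph{CCC}, 2022.
\bibitem[Lev87]{lev87} L.~Levin. One way functions and pseudorandom generators. \emph{Combinatorica}, 7(4), 1987.
\bibitem[LMN93]{lmn93} N.~Linial, Y.~Mansour, and N.~Nisan. Constant depth circuits, Fourier transform, and learnability. \emph{Journal of the ACM}, 40(3), 1993.
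\bibitem[NR04]{nr04} M.~Naor and O.~Reingold. Number-theoretic constructions of efficient pseudo-random functions. \emph{Journal of the ACM}, 51(2), 2004.
\bibitem[O'D14]{odo14} R.~O'Donnell. \emph{Analysis of Boolean Functions}. Cambridge University Press, 2014.
\bibitem[Ope26]{ope26} OpenAI. Average sensitivity of polynomial threshold functions. Preprint, \url{github.com/openai/math}, September 2026.
\bibitem[OST20]{ost20} R.~O'Donnell, R.~Servedio, and L.-Y.~Tan. Fooling Gaussian PTFs via local hyperconcentration. In \emph{STOC}, 2020.
\bibitem[PS94]{ps94} R.~Paturi and M.~Saks. Approximating threshold circuits by rational functions. \emph{Information and Computation}, 112(2), 1994.
\bibitem[RR97]{rr97} A.~Razborov and S.~Rudich. Natural proofs. \emph{Journal of Computer and System Sciences}, 55(1), 1997.
\bibitem[SRK94]{srk94} K.-Y.~Siu, V.~Roychowdhury, and T.~Kailath. Rational approximation techniques for analysis of neural networks. \emph{IEEE Transactions on Information Theory}, 40(2), 1994.
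\bibitem[Tel18]{tel18} R.~Tell. Quantified derandomization of linear threshold circuits. In \emph{STOC}, 2018.
\bibitem[WC81]{wc81} M.~Wegman and J.~L.~Carter. New hash functions and their use in authentication and set equality. \emph{Journal of Computer and System Sciences}, 22(3), 1981.
\bibitem[ZL26]{zl26} H.~Zhou and J.~Li. ScaleShift: Base-two wire lower bounds for threshold circuits. arXiv:2612.00239, 2026.
\end{thebibliography}

\end{document}
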